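\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\Zl}{{\ZZ_{(2)}}}
\newcommand{\CA}{{\mathcal{A}}}
\newcommand{\CB}{{\mathcal{B}}}
\newcommand{\CO}{{\mathcal{O}}}
\newcommand{\D}{{\mathcal{D}}}
\newcommand{\FA}{{\mathfrak{A}}}
\newcommand{\FC}{{\mathfrak{C}}}
\newcommand{\FH}{{\mathfrak{H}}}
\newcommand{\Ag}{{\mathsf{A}}}
\newcommand{\LG}{{\mathsf{LG}}}
\newcommand{\IG}{{\mathsf{IG}}}
\newcommand{\Fl}{{\mathsf{Fl}}}
\newcommand{\Symp}{{\mathsf{Sp}}}
\newcommand{\GSp}{{\mathsf{GSp}}}
\newcommand{\Hom}{\mathop{\mathsf{Hom}}\nolimits}
\newcommand{\Ker}{\mathop{\mathsf{Ker}}\nolimits}
\renewcommand{\Im}{\mathop{\mathsf{Im}}\nolimits}
\newcommand{\tmin}{{\theta_{\min}}}
\newcommand{\lan}{\langle}
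\newcommand{\ran}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Minimal classes and stably rational threefolds]
{Minimal classes and the number of moduli\\ of stably rational threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

We compare two classes of complex principally polarized abelian varieties
$(A,\theta)$ of dimension~$g$. The first consists of Jacobians of curves.
The second consists of those $A$ on which the minimal class
$\tmin=\theta^{g-1}/(g-1)!$ is the class of an algebraic $1$-cycle with
integer coefficients. The first class is contained in the second, and we
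ask how much larger the second can be.

Both classes come from rationality problems. Clemens and Griffiths \cite{CG}
showed that the intermediate Jacobian of a rational threefold is a product of
Jacobians, and deduced that a smooth cubic threefold $Y$ is irrational.
Kuznetsov \cite{Ku} found a component $\CA_Y\subset\D^b(Y)$ which is shared by
all $V_{14}$ threefolds birational to $Y$, and proposed to use such components
as birational invariants. The category $\CA_Y$ does determine $Y$ \cite{BMMS},
and any such component has an intermediate Jacobian of its own \cite{Pe}.
For stable rationality the second class takes the place of the first:
by a theorem of Voisin \cite{Vo}, the minimal class is algebraic on the
intermediate Jacobian of a stably rational threefold. Its algebraicity is
also equivalent to the integral Hodge conjecture for $1$-cycles on $A$
\cite{BG}.

Until recently no variety outside the second class was known.
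Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that no odd multiple
of $\tmin$ is algebraic if $A$ is very general and $g\ge4$, or if $A$ is the
intermediate Jacobian of a very general cubic threefold. Stronger divisibility
results for very general $A$ are obtained in \cite{ES}. On the other hand,
stably rational smooth cubic threefolds exist \cite{TZ}. The method of
\cite{EGS} applies to families with a suitable matroidal degeneration,
and it leaves open the size of the exceptional locus in the moduli space
$\Ag_g$, whose dimension is $g(g+1)/2$.

Our purpose is to find this size. Let $\mu(A)$, the {\em number of moduli}\/
of $A$, be the transcendence degree over $\QQ$ of the point
$[A,\theta]\in\Ag_g(\CC)$. Call $A$ {\em Hodge generic}\/ if its
Mumford--Tate group is $\GSp_{2g}$. The main result, theorem~\ref{main}, says
that {\em if $g\ge2$, $A$ is Hodge generic, and an odd multiple of $\tmin$ is
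algebraic, then}
$$
\mu(A)\le 3g-3. \eqno{(*)}
$$
The bound is attained by the Jacobian of a very general curve. Thus the
integral Hodge conjecture for $1$-cycles fails at a very general point of
{\em every}\/ subvariety of $\Ag_g$ which contains a Hodge generic point and has
larger dimension than the Jacobian locus. Nothing is assumed about
degenerations of the subvariety. The proof is independent of \cite{EGS} and
uses neither matroids nor machine computation. Applied to $\Ag_g$ itself,
it recovers the theorem of \cite{EGS} on curve classes of very general
abelian varieties.

For threefolds the inequality means that the count of moduli which follows
from the Clemens--Griffiths criterion obstructs stable rationality as well.
It also gives an obstruction of the kind sought in \cite{Ku}. If the
intermediate Jacobian of a category $\CA$ is Hodge generic and violates $(*)$,
then no rationally connected threefold having $\CA$ as a component is stably
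rational.

We do not reach the problem on cubics themselves. Very general cubic
fourfolds are irrational \cite{KKPY}, and very general quartics of every
dimension are stably irrational \cite{BBPZ}, but our method says nothing on
stable rationality of cubics of dimension at least~$4$. Nor does $(*)$
apply to $\CA_Y$, which has $g=5$ and at most $10$ moduli;
see remark~\ref{cubics}.

Several ingredients come from earlier work. The invariant we use is the
harmonic volume of Harris \cite{Ha}, extended to cycles on a torus; its
half-integer values already occur there. The vanishing of Abel--Jacobi
invariants in large families goes back to Green, Voisin and Nori \cite{No}.
Differentiating them in directions which preserve two holomorphic forms is an
idea of Collino and Pirola \cite{CP}, and the map $\lambda$ in Step~2 is modelled
on the periods of an integrable system \cite{DM}. Producing non-simple
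members of a family by density follows Colombo and Pirola \cite{CoP}, and the
use of the Ax--Schanuel theorem for this follows \cite{EtS,KU}. That theorem
was applied to normal functions of Ceresa cycles in \cite{GZ}.

\bigskip

In section~2 we show that a large family has a member which contains, up to
odd isogeny, the cube of a certain elliptic curve, and we describe deformations
of this member. In section~3 we prove $(*)$. Section~4 contains the
applications to derived categories and threefolds. Appendix~A constructs the
harmonic volume, and Appendix~B computes it in the simplest degeneration.

\subsection*{Notation}
The base field is $\CC$. Throughout the paper:
\begin{itemize}\renewcommand{\labelitemi}{-}
\item $\Zl$ is the ring of fractions with odd denominator, and $\ZZ_2$ is its
completion;
\item $\FA\to S$ is a family of principally polarized abelian varieties $A_s$
of dimension $g$, and $d=\dim S$;
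\item $H=H^1(A_s,\ZZ)$, with the unimodular skew form
$\lan x,y\ran=\int x\wedge y\wedge\tmin$;
\item $F_s=H^{1,0}(A_s)\subset H_\CC$, and $F^p_s$ is the Hodge filtration
on tensor spaces of $H_\CC$;
\item $\LG$ is the Lagrangian Grassmannian of $H_\CC$;
\item $\FH(N)$ is the Siegel space of a symplectic lattice $N$, so that
$\FH(H)\subset\LG$;
\item $\Lambda^2_0N$ is the kernel of the form $\lan\,,\ran$ on $\Lambda^2N$;
\item $r_k=g+(g-1)+\dots+(g-k+1)$; in particular $r_2=2g-1$ and $r_3=3g-3$;
\item $\CO=\ZZ[(1+\sqrt{-7})/2]$ and $E_0=\CC/\CO$.
\end{itemize}

\section{Geometry}

In this section $g\ge4$, the base $S$ is a smooth connected variety, the period
map of $\FA\to S$ is an immersion, and some fiber is Hodge generic. The points
with Hodge generic fibers then form the complement of countably many proper
subvarieties, so they are dense in the classical topology. Fix a small ball
$U\subset S$. Over $U$ the lattice $H$ is constant, and the period map is
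$U\to\LG$, $s\mapsto F_s$.

\subsection*{Constant holomorphic forms}

For an isotropic subspace $V\subset H_\CC$ of dimension $k$ put
$$
\LG_V=\{F\in\LG\mid V\subset F\},\qquad U_V=\{s\in U\mid V\subset F_s\}.
$$
The subvariety $\LG_V$ is smooth of codimension $r_k$. We will use the
Ax--Schanuel theorem in the following form.

\begin{theorem}[{\cite[Theorem~1.1]{MPT}}]\label{as}
Let $\Gamma\subset\FH(H)\times\Ag_g$ be the graph of the uniformization map and
let $W\subset\LG\times\Ag_g$ be an irreducible algebraic subvariety.
If an irreducible analytic component of $W\cap\Gamma$ has dimension greater
than $\dim W-\dim\Ag_g$, then its image in $\Ag_g$ lies in a proper weakly
special subvariety.
\end{theorem}

\begin{lemma}\label{bound}
Assume that $A_s$ is Hodge generic and $V\subset F_s$ has dimension $k$.
If $\Sigma\subset U_V$ is a connected complex submanifold of positive dimension
passing through $s$, then $\dim\Sigma\le d-r_k$.
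\end{lemma}
\begin{proof}
Let $Z$ be the closure of the image of $S$ in $\Ag_g$ and let
$W=\LG_V\times Z$. Then $\dim W-\dim\Ag_g=d-r_k$, and $\Sigma$ is immersed
in $W\cap\Gamma$. If $\dim\Sigma>d-r_k$, theorem~\ref{as} puts $[A_s]$ on a
proper weakly special subvariety of positive dimension. But the adjoint group
of $\GSp_{2g}$ is simple, so the only weakly special subvarieties through a
Hodge generic point are the point itself and $\Ag_g$.
\end{proof}

\begin{definition}
A pair $(s,V)$ with $s\in U$ and $V\subset F_s$ is {\em transversal}\/ if the
period map is transversal to $\LG_V$ at $s$.
\end{definition}

Let $G_k\to U$ be the Grassmann bundle of all pairs $(s,V)$ with $\dim V=k$,
and let $\Phi_k:G_k\to\IG(k,H_\CC)$, $(s,V)\mapsto V$, be the map to the
isotropic Grassmannian. Its fiber over $V$ is $U_V$, and
$\dim G_k-\dim\IG(k,H_\CC)=d-r_k$.

\begin{lemma}\label{trans}
$(i)$ A pair $(s,V)$ is transversal iff $\Phi_k$ is a submersion at $(s,V)$.
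In particular, transversal pairs form an open subset of $G_k$.

$(ii)$ If $d\ge r_k$, this subset is nonempty.
\end{lemma}
\begin{proof}
$(i)$ Let $\Fl$ be the variety of flags $V\subset F$. The image of the tangent
space of $G_k$ in that of $\Fl$ is the preimage of $T_sU$ under the submersion
$\Fl\to\LG$. The fiber of the submersion $\Fl\to\IG(k,H_\CC)$ over $V$ maps
isomorphically to $\LG_V$. So both conditions say that $T_sU$ and the tangent
space of $\LG_V$ span the tangent space of $\LG$.

$(ii)$ The open set on which $\Phi_k$ has maximal rank contains a pair $(s,V)$
with $A_s$ Hodge generic. Near $s$ the fiber $U_V$ is a manifold. If $\Phi_k$
were not a submersion there, its dimension would be greater than $d-r_k\ge0$,
contrary to lemma~\ref{bound}.
\end{proof}

\subsection*{A special fiber}

\begin{proposition}\label{cm}
If $d\ge3g-3$, there are a point $s_0\in U$ and an orthogonal direct summand
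$L\subset H\otimes\Zl$ of rank $6$ such that
\begin{itemize}
\item at $s_0$ the module $L$ is a Hodge substructure, isomorphic together with
its form to $H^1(E_0^3,\Zl)$ with the product polarization;
\item the pair $(s_0,L^{1,0})$ is transversal.
\end{itemize}
\end{proposition}
\begin{proof}
Identify the symplectic lattice $H^1(E_0^3,\ZZ)$ with an orthogonal summand
$L_0$ of $H$ and put $V_0=H^{1,0}(E_0^3)\subset H_\CC$. By lemma~\ref{trans} the
image under $\Phi_3$ of the set of transversal pairs is open and nonempty.
Its members, like $V_0$, are isotropic subspaces which are positive for the
Hermitian form of the polarization. The group $\Symp(H_\RR)$ acts transitively
on such subspaces. Its subgroup $\Symp(H\otimes\Zl)$ is dense, because
$\Symp(H_\RR)$ is generated by root subgroups and $\Zl$ is dense in $\RR$.
Hence some pair $(s_0,\gamma V_0)$ with $\gamma\in\Symp(H\otimes\Zl)$ is
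transversal. Take $L=\gamma(L_0\otimes\Zl)$.
\end{proof}

\subsection*{Deformations of the special fiber}

Fix $s_0$ and $L$ as above. By a {\em splitting}\/ we mean an orthogonal
decomposition $L=N\oplus P$ into Hodge substructures at $s_0$ of ranks $4$ and
$2$ respectively. Put $N_\ZZ=N\cap H$ and $P_\ZZ=P\cap H$. Let $M$ be a small
neighborhood of $s_0$ in the set of those $s\in U$ at which both $N$ and $P$
are Hodge substructures. For $s\in M$ the variety $A_s$ has as quotients an
abelian surface $A'_s$ and an elliptic curve $E_s$ with
$$
H^1(A'_s,\ZZ)=N_\ZZ,\qquad H^1(E_s,\ZZ)=P_\ZZ.
$$

\begin{lemma}\label{locus}
One can choose $M$ to be a smooth ball with the following properties.

$(i)$ The map $M\to\FH(N)\times\FH(P)$ is a submersion, and the pair
$(s,N^{1,0}_s)$ is transversal for all $s\in M$.

$(ii)$ For any $s\in M$ there are a smooth connected algebraic curve $B$ and a
morphism $(B,b_0)\to(S,s)$ taking a neighborhood of $b_0$ into $M$, such that
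the above quotients extend over $B$ to a constant abelian surface and to a
non-isotrivial elliptic curve with a level~$2$ structure.
\end{lemma}
\begin{proof}
$(i)$ The locus in $\FH(H)$ where $N$ and $P$ are Hodge substructures is
$\FH(N)\times\FH(P)\times\FH(L^\perp)$. The fiber through $F_{s_0}$ of its
projection to the first two factors is $\FH(H)\cap\LG_{L^{1,0}}$, and the
period map is transversal to this fiber. This gives the smoothness and the
first claim. The second claim holds at $s_0$ since
$\LG_{L^{1,0}}\subset\LG_{N^{1,0}}$, and near $s_0$ by lemma~\ref{trans}.

$(ii)$ Suitable multiples of the projectors onto $N$ and $P$ are endomorphisms
of $A_{s_0}$. The scheme of pairs of endomorphisms of the fibers of $\FA$ is
unramified over $S$, and its reduced germ at this pair is the germ of $M$.
Thus $M$ is a classical open subset of a smooth algebraic variety over $S$ on
which both quotients are defined. Consider on this variety the fiber through
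$s$ of the moduli map of the polarized abelian surface. Near $s$ it coincides
with a fiber of $M\to\FH(N)$, so by $(i)$ the invariant $j(E)$ is not constant
on it. Choose in it an irreducible curve through $s$ on which $j(E)$ is not
constant, normalize it, and add level $4$ structures to both quotients.
\end{proof}

\section{One-cycles}

\subsection*{Preliminaries}

Let $T$ be a compact real torus. We identify $x\in H^1(T,\ZZ)$ with a
homomorphism $T\to\RR/\ZZ$ and write $dx$ for the corresponding invariant form.
All chains are piecewise smooth and have integer coefficients. The following
is proved in Appendix~A.

\begin{proposition}\label{vol}
To every $2$-cycle $z$ on a torus $T$ one can attach a trilinear form
$w_z:H^1(T,\ZZ)^{\otimes3}\to\RR/\ZZ$, additive in $z$, so that

$(i)$ $w_{f_*z}(x,y,u)=w_z(f^*x,f^*y,f^*u)$ for any homomorphism of tori $f$;

$(ii)$ $w_{\partial\Psi}(x,y,u)=\int_\Psi dx\wedge dy\wedge du$ for any
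$3$-chain $\Psi$;

$(iii)$ $w_z(y,x,u)=-w_z(x,y,u)$ and $w_z(x,x,u)=\frac12\int_z dx\wedge du$.
\end{proposition}

We call $w_z$ the {\em harmonic volume}\/ of $z$. Now let $\FC_i\to S$ be
finitely many smooth projective families of connected curves, let
$f_i:\FC_i\to\FA$ be morphisms over $S$, and let $n_i\in\ZZ$. Consider the cycles
\begin{equation}\label{zs}
z_s=\sum n_i\,{f_i}_*[C_{i,s}]
\end{equation}
and put $w_s=w_{z_s}$. Locally on $S$ the map $s\mapsto w_s$ lifts to a smooth
map into real trilinear forms (see the proof below). We extend such lifts
linearly to $H_\CC$. Their differential $dw$ does not depend on the lift.

\begin{lemma}\label{type}
The form $dw$ takes values in $(\Lambda^3H_\CC)^*$. If
$\Omega\in F^2_s\Lambda^3H_\CC$, then the covector $(dw)_s(\Omega)$ has type
$(1,0)$. If $\Omega\in F^3_s\Lambda^3H_\CC$, then it is zero.
\end{lemma}
\begin{proof}
Over a ball, the flat trivialization identifies $\FA$ with the product of the
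ball and a real torus. So the forms $dx$, $x\in H_\CC$, are defined on the
total space. Applying proposition~\ref{vol}~$(ii)$ to the chain swept out by
$z_s$ along a path, we see that $w$ is smooth and
$$
dw(x,y,u)=\sum n_i\int_{\FC_i/S}f_i^*(dx\wedge dy\wedge du).
$$
The horizontal leaves of the trivialization are holomorphic sections of $\FA$,
and $dx$ vanishes on them. Therefore, if $x\in F_s$, the form $dx$ has type
$(1,0)$ on the total space at all points of $A_s$. It follows that a class of
type $(p,q)$ at $s$ gives a form of type $(p,q)$ along $A_s$. Its integral
over the curves has type $(p-1,q-1)$.
\end{proof}

\subsection*{The number of moduli}

\begin{theorem}\label{main}
Let $(A,\theta)$ be a Hodge generic principally polarized abelian variety of
dimension $g\ge2$. If $m\tmin$ is the class of an algebraic $1$-cycle for some
odd integer $m$, then $\mu(A)\le3g-3$.
\end{theorem}

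\begin{corollary}\label{sub}
Let $g\ge4$ and let $Z\subset\Ag_g$ be an irreducible subvariety which contains
a Hodge generic point. If $\dim Z>3g-3$, then for a very general $[A]\in Z$ the
class of every curve on $A$ is an even multiple of $\tmin$.
The closure of the Jacobian locus shows that the bound is sharp.
\end{corollary}
\begin{proof}
A very general point of $Z$ is Hodge generic, so its integral Hodge classes
of degree $2g-2$ are the multiples of $\tmin$. It is also generic over a
countable field of definition of $Z$, so $\mu(A)\ge\dim Z$.
\end{proof}

\begin{corollary}
If $A$ is Hodge generic, $g\ge2$ and $\mu(A)>3g-3$, then for any abelian
variety $A''$ every isogeny from $A\times A''$ to a product of Jacobians $J$
has even degree.
\end{corollary}
\begin{proof}
Otherwise there are homomorphisms $i:A\to J$ and $p:J\to A$ such that $pi$ is
an odd integer $k$. The integral Hodge conjecture for $1$-cycles holds on $J$
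by \cite{BG}. Hence $p_*i_*\tmin=k^2\tmin$ is algebraic.
\end{proof}

We now prove theorem~\ref{main} by contradiction. Assume that
$\mu(A)\ge3g-2$; this forces $g\ge4$. The argument has four steps.

\begin{description}
\item[Step 1]
We spread out $A$ and the cycle over a base of dimension $d\ge3g-2$, to which
section~2 applies.
\item[Step 2]
We show that if two holomorphic forms $\omega_1,\omega_2$ stay holomorphic in
a deformation, then $w(\omega_1,\omega_2,\eta)$ stays constant for all $\eta$
orthogonal to them. Only here do we need $d>3g-3$ rather than $d\ge3g-3$.
\item[Step 3]
Given a splitting $L=N\oplus P$ at the special fiber, we degenerate the
elliptic curve and keep the abelian surface fixed. This shows that $w_{s_0}$
vanishes on $\Lambda^2_0N\otimes P$, up to odd torsion.
\item[Step 4]
We check that these conditions, taken for all splittings, contradict the
relation $w(x,x,u)=\frac m2\lan x,u\ran$.
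\end{description}

\subsection*{Step 1}

Write the cycle as an integer combination of images of smooth connected
curves. These data, together with $(A,\theta)$, are defined over a finitely
generated extension of $\overline\QQ$. So they extend to a family as in
(\ref{zs}) over a smooth connected variety, and the closure $Z$ of its image in
$\Ag_g$ has dimension $\mu(A)$. Since $[A]\in Z$, a very general point of $Z$ is
Hodge generic. Replace the base by an irreducible subvariety $S$ which is
dominant and generically finite over $Z$. Shrink $S$ so that it is smooth and
the period map is an immersion. Then $d=\mu(A)\ge3g-2$, and the assumptions of
section~2 hold.

The class of $z_s$ is $m\tmin$ for all $s$. So proposition~\ref{vol}~$(iii)$
gives
\begin{equation}\label{half}
w_s(x,y,u)+w_s(y,x,u)=0,\qquad w_s(x,x,u)=\tfrac m2\lan x,u\ran
\qquad\text{in $\RR/\ZZ$}.
\end{equation}
We fix a smooth real lift $\tilde w$ of $w$ over $U$.

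\subsection*{Step 2}

\begin{proposition}\label{const}
Let $(s,V)$ be a transversal pair, where $V$ has a basis $\omega_1,\omega_2$.
Then for every $\eta\in V^\perp$ the function
$t\mapsto\tilde w_t(\omega_1,\omega_2,\eta)$ is constant on $U_V$ near $s$.
\end{proposition}
\begin{proof}
Near $s$ the set $U_V$ is a manifold of dimension $d-r_2\ge g-1$. Consider the map
$$
\lambda:U_V\to(V^\perp)^*\cong H_\CC/V,\qquad
\lambda(t)=\tilde w_t(\omega_1,\omega_2,-),
$$
where the isomorphism is given by the symplectic form. For $t\in U_V$ we have
$\omega_1\wedge\omega_2\wedge\eta\in F^2_t$, so $\lambda$ is holomorphic by
lemma~\ref{type}. If $\eta\in F_t$, this class lies in $F^3_t$. Hence the image
of $d\lambda_t$ annihilates $F_t$. As $F_t$ is Lagrangian, this means that
\begin{equation}\label{image}
d\lambda_t(T_tU_V)\subset F_t/V.
\end{equation}

Let $r$ be the maximum of the rank of $d\lambda_s$ over all transversal pairs
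$(s,V)\in G_2$. We have to show that $r=0$. By (\ref{image}) we know that
$r\le g-2$. The maximum is attained on an open subset of $G_2$, so we can choose
$(s,V)$ in this subset with $A_s$ Hodge generic. Near $s$ the map $\lambda$ is
then a submersion onto an $r$-dimensional submanifold of $H_\CC/V$. Let $V'/V$ be
the tangent space of this submanifold at $\lambda(s)$, and let $\Sigma$ be the
local fiber of $\lambda$ through $s$. Then
$$
\dim V'=r+2,\qquad \dim\Sigma=d-r_2-r\ge(g-1)-(g-2)=1.
$$
For all $t\in\Sigma$ the image of $d\lambda_t$ is $V'/V$. So (\ref{image}) gives
$\Sigma\subset U_{V'}$, and lemma~\ref{bound} gives $d-r_2-r\le d-r_{r+2}$.
If $r\ge1$, this reads
$$
(g-2)+(g-3)+\dots+(g-r-1)\le r.
$$
The left side is a sum of $r$ positive integers, the first of which is at
least~$2$. This is impossible, hence $r=0$.
\end{proof}

\begin{remark}
When $d=3g-3$ the argument allows one more case: $r=g-2$ and $\Sigma$ is a
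point. This is how Jacobians escape the theorem.
\end{remark}

\subsection*{Step 3}

Choose $s_0$ and $L$ as in proposition~\ref{cm}. Reducing $\tilde w_{s_0}$
modulo $\Zl$ we get a $\Zl$-linear map
$$
\bar w:L^{\otimes3}\to\RR/\Zl.
$$
It does not depend on the lift, and it satisfies (\ref{half}) modulo $\Zl$.

\begin{proposition}\label{vanish}
For every splitting $L=N\oplus P$ the restriction of $\bar w$ to
$N\otimes N\otimes P$ factors through $\Lambda^2N\otimes P$ and vanishes on
$\Lambda^2_0N\otimes P$.
\end{proposition}
\begin{proof}
Since $N$ is orthogonal to $P$, the first claim follows from (\ref{half}).
Let $M$ be as in lemma~\ref{locus}. For the same reason, the restriction of
$w_s$ to $N_\ZZ\otimes N_\ZZ\otimes P_\ZZ$ has a smooth lift
$$
\ell_s\in\Hom(\Lambda^2N_\ZZ\otimes P_\ZZ,\RR),\qquad s\in M.
$$
Let $\kappa_s$ be a generator of $\Lambda^2N^{1,0}_s$ depending
holomorphically on $s$.

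First we show that for each $s\in M$ there is
$n\in\Hom(\Lambda^2N\otimes P,\Zl)$ such that
\begin{equation}\label{period}
(\ell_s-n)(\kappa_s\otimes\eta)=0\qquad\text{for all $\eta\in P_\CC$}.
\end{equation}
Take the curve $B$ of lemma~\ref{locus}~$(ii)$ and continue $\ell$ to its
universal cover. The space $V=N^{1,0}_s$ consists of holomorphic forms at all
points of $B$. So for fixed $\eta\in P_\CC$ the function
$b\mapsto\ell_b(\kappa_s\otimes\eta)$ is holomorphic by lemma~\ref{type}. Since
$P_\CC\subset V^\perp$, it is constant near $b_0$ by proposition~\ref{const}.
Therefore it is constant everywhere.

The completion of $B$ maps onto the complete modular curve of level $2$, whose
three cusps correspond to the nonzero elements of $P_\ZZ/2P_\ZZ$. Follow a path
from $b_0$ to a puncture over a given cusp. Along it we can write
$E_b=\CC/(\ZZ+\ZZ\tau_b)$ with $\tau_b$ continuous and $\Im\tau_b\to\infty$. The
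homomorphism $\zeta\mapsto\Im\zeta/\Im\tau_b$ is a flat class $\rho\in P_\ZZ$,
and its reduction modulo $2$ is the element corresponding to the cusp.
By proposition~\ref{vol}~$(i)$ we may apply proposition~\ref{cusp} of
Appendix~B to the images of the cycles $z_b$ in $A'_s\times E_b$. We get
$$
\ell_s(\kappa_s\otimes\rho)=n_\rho(\kappa_s)
\qquad\text{for some $n_\rho\in\Hom(\Lambda^2N_\ZZ,\ZZ)$}.
$$
The classes $\rho$ obtained from two different cusps form a basis of $P$ over
$\Zl$. This proves (\ref{period}).

For fixed $n$ and $\eta$ the left side of (\ref{period}) is holomorphic in
$s\in M$, again by lemma~\ref{type}. There are only countably many $n$. Hence,
by Baire's theorem and the identity theorem, one $n$ works on the whole of $M$.

Now take $\eta\in P^{1,0}_{s_0}$ and differentiate (\ref{period}) at $s_0$.
The term containing $d\ell$ vanishes, since
$\kappa_{s_0}\wedge\eta\in F^3_{s_0}$. So
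$(\ell_{s_0}-n)(d\kappa\otimes\eta)=0$. The Pl\"ucker embedding identifies
$\FH(N)$ with an open subset of a quadric in $\PP(\Lambda^2_0N_\CC)$, and
$M\to\FH(N)$ is a submersion. Thus $\kappa_{s_0}$ and its derivatives span
$F^1\Lambda^2_0N_\CC$. We conclude that $\ell_{s_0}-n$ vanishes on
$$
F^2\Lambda^2_0N_\CC\otimes P_\CC+F^1\Lambda^2_0N_\CC\otimes P^{1,0}
=F^2(\Lambda^2_0N\otimes P)_\CC.
$$
This functional is real and the Hodge structure has weight $3$. Hence
$\ell_{s_0}=n$ on $\Lambda^2_0N\otimes P$.
\end{proof}

\subsection*{Step 4}

Let $K=\Ker\bar w\subset L^{\otimes3}$, and denote $-\otimes_\Zl\ZZ_2$ by a
hat. The submodule $\hat K\subset\hat L^{\otimes3}$ is closed, and
$\hat K\cap L^{\otimes3}=K$. By (\ref{half}) we have
\begin{equation}\label{skew}
x\otimes y\otimes u+y\otimes x\otimes u\in\hat K
\qquad\text{for all $x,y,u\in\hat L$}.
\end{equation}

The ring $\CO$ acts on $L$, and $\lan\alpha x,y\ran=\lan x,\bar\alpha y\ran$.
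Every $\CO$-stable submodule of $L$ is a Hodge substructure at $s_0$. Since $2$
splits in $\CO$, we have $\CO\otimes\ZZ_2=\ZZ_2\times\ZZ_2$, and conjugation
exchanges the factors. Therefore $\hat L=L_+\oplus L_-$, where the summands are
isotropic of rank~$3$ and dual to each other.

\begin{lemma}\label{incid}
If $u\in L_-$ is primitive and $x,y\in L_+$ are orthogonal to $u$, then
$x\otimes y\otimes u\in\hat K$.
\end{lemma}
\begin{proof}
Choose $a\in L_+$ with $\lan a,u\ran=1$. Approximate $a+u$ by $e\in L$ and write
$e=a'+u'$ with $a'\in L_+$, $u'\in L_-$. Put $P=(\CO\otimes\Zl)e$. Then $\hat P$
is spanned by $a'$ and $u'$, and $\lan a',u'\ran$ is a unit. So $P$ and its
orthogonal complement $N$ in $L$ form a splitting. The vectors
$$
x'=x-\frac{\lan x,u'\ran}{\lan a',u'\ran}\,a',\qquad
y'=y-\frac{\lan y,u'\ran}{\lan a',u'\ran}\,a'
$$
lie in $\hat N\cap L_+$, hence $\lan x',y'\ran=0$. By proposition~\ref{vanish}
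we have $x'\otimes y'\otimes u'\in\hat K$. When $e$ tends to $a+u$, this tensor
tends to $x\otimes y\otimes u$.
\end{proof}

Let $a_1,a_2,a_3$ and $u_1,u_2,u_3$ be dual bases of $L_+$ and $L_-$. Denote by
$[ij;k]$ the class of $a_i\otimes a_j\otimes u_k$ modulo $\hat K$. By
(\ref{skew}) we have $[ji;k]=-[ij;k]$. We apply lemma~\ref{incid} to the seven
nonzero sums of the vectors $u_k$.

\begin{enumerate}
\item For $u=u_k$ we get $[ij;k]=0$ whenever $k\notin\{i,j\}$.
\item Let $i,j,k$ be distinct. The tensor $(a_i-a_j)\otimes a_k\otimes(u_i+u_j)$
gives $[ik;i]=[jk;j]$. Denote this class by $c_k$.
\item The tensor $(a_1-a_3)\otimes(a_2-a_3)\otimes(u_1+u_2+u_3)$ gives
\begin{align*}
0&=[12;1]+[12;2]-[13;1]-[13;3]-[32;3]-[32;2]+[33;3]\\
 &=c_2-c_1-c_3+c_1-c_2+c_3+[33;3]=[33;3].
\end{align*}
\end{enumerate}

Choose $x,u\in L$ congruent to $a_3,u_3$ modulo $2$. The difference
$x\otimes x\otimes u-a_3\otimes a_3\otimes u_3$ is a sum of tensors of the form
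(\ref{skew}). Hence $x\otimes x\otimes u\in K$. On the other hand,
$\bar w(x,x,u)=\frac m2\lan x,u\ran$ is nonzero in $\RR/\Zl$, because both $m$
and $\lan x,u\ran$ are odd. This contradiction proves theorem~\ref{main}. \qed

\section{Derived categories and stable rationality}

\subsection*{Components}

Let $X$ be a smooth projective rationally connected threefold and let
$\D^b(X)=\lan\CA,\CB\ran$ be a semiorthogonal decomposition. The odd rational
cohomology of $X$ lies in degree $3$. So, modulo torsion, the Chern character
identifies $K_1^{\mathrm{top}}(X)$ with $H^3(X,\ZZ)$, and the Euler form with
the intersection form up to sign. By \cite[Section~5]{Pe} there is a
decomposition of Hodge structures
$$
K_1^{\mathrm{top}}(X)=K_1^{\mathrm{top}}(\CA)\oplus K_1^{\mathrm{top}}(\CB),
$$
which is semiorthogonal for the Euler form. This form is skew-symmetric, so
the decomposition is orthogonal. Thus
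$$
J(X)=J(\CA)\times J(\CB)
$$
as principally polarized abelian varieties, and $J(\CA)$ depends only on $\CA$
up to an equivalence given by a kernel functor.

\begin{theorem}\label{cat}
Assume that $J(\CA)$ is Hodge generic of dimension $g\ge2$ and that
$\mu(J(\CA))>3g-3$. Then $X$ has no integral cohomological decomposition of the
diagonal. In particular, $X$ is neither stably nor retract rational.
\end{theorem}
\begin{proof}
If such a decomposition exists, the minimal class of $J(X)$ is algebraic by
\cite[Theorem~1.6]{Vo}. Its pushforward to $J(\CA)$ is the minimal class of
$J(\CA)$. This contradicts theorem~\ref{main}.
\end{proof}

The bound is sharp here too. The blowup of $\PP^3$ along a very general curve
$C$ of genus $g$ is rational, and it has the component $\D^b(C)$ with $3g-3$
moduli.

\subsection*{Examples}

Prym varieties of dimension $g\ge5$ form an irreducible family of dimension
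$3g$. Its closure ${\mathsf P}_g\subset\Ag_g$ contains the Jacobian locus in
codimension $3$.

\begin{corollary}
Let $g\ge5$ and let $Z\subset{\mathsf P}_g$ be an irreducible subvariety of
codimension at most $2$ which contains a Hodge generic point. Let $X$ be a
standard conic bundle over a rational surface with smooth connected
discriminant curve. If the Prym variety of the discriminant double cover is a
very general point of $Z$, then $X$ is not stably rational.
\end{corollary}
\begin{proof}
The Prym variety is $J(X)$, see \cite{Be,Bel}. Apply theorem~\ref{cat} to
$\CA=\D^b(X)$.
\end{proof}

\begin{remark}\label{cubics}
For a cubic threefold $Y$, and for the $V_{14}$ threefolds birational to it, we
have $\mu(J(\CA_Y))\le10$, while $3g-3=12$. So theorem~\ref{cat} does not apply.
Theorem~\ref{main} shows that a subvariety of $\Ag_5$ with a Hodge generic
point, along which $\tmin$ is algebraic, has codimension at least $3$. This
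agrees with the loci of codimension at most $3$ found in \cite[Theorem~1.7]{Vo}
in the moduli space of cubics. We do not prove that this moduli space contains
no larger locus of the same kind.
\end{remark}

\appendix

\section{The harmonic volume of a cycle on a torus}

Here we prove proposition~\ref{vol}. Fix a fundamental cycle of $\RR^2/\ZZ^2$.
For $a,b\in H_1(T,\ZZ)$ let $t(a,b)$ be its image under the homomorphism
$(p,q)\mapsto pa+qb$, and put
$$
\beta(a,b)=(a+b)^{\otimes3}-a^{\otimes3}-b^{\otimes3}.
$$
This is a symmetric integral trilinear form on $H^1(T,\ZZ)$. The class of
$t(a,b)$ in $H_2(T,\ZZ)=\Lambda^2H_1(T,\ZZ)$ is $a\wedge b$. So any $2$-cycle
can be written as $z=\sum k_j\,t(a_j,b_j)+\partial\Psi$, and we define
\begin{equation}\label{def}
w_z(x,y,u)=\int_\Psi dx\wedge dy\wedge du+
\frac12\sum k_j\,\beta(a_j,b_j)(x,y,u)\pmod\ZZ.
\end{equation}

\begin{lemma}
The right side of $(\ref{def})$ depends only on $z$.
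\end{lemma}
\begin{proof}
Changing $\Psi$ by a cycle changes the integral by an integer. It remains to
show that the right side vanishes when $z=0$. In this case
$\sum k_j\,a_j\wedge b_j=0$, so it is enough to consider the formal sums
$$
(a,a),\qquad (a+a',b)-(a,b)-(a',b),\qquad (a,b+b')-(a,b)-(a,b'),
$$
which generate the relations in the exterior square.

The cycle $t(a,a)$ bounds a chain inside a circle, on which the integral is
zero, and $\beta(a,a)=6a^{\otimes3}$ is even. The second sum gives, up to sign
and up to boundaries inside $2$-tori, the boundary of the prism
$$
\{pa+p'a'+qb\mid 0\le p'\le p\le1,\ q\in\RR/\ZZ\}.
$$
The integral over the prism is $\pm\frac12\delta$, where $\delta$ is the
determinant of the values of $x,y,u$ on $a,a',b$. The form
$\beta(a+a',b)-\beta(a,b)-\beta(a',b)$ is the sum of the six permutations of
$a\otimes a'\otimes b$, so its value is congruent to $\delta$ modulo $2$. Thus
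the two terms of (\ref{def}) cancel modulo $\ZZ$. The third sum is treated in
the same way.
\end{proof}

Additivity and properties $(i)$, $(ii)$ are clear from (\ref{def}). The first
term of (\ref{def}) is alternating, and the second is symmetric and killed
by~$2$. Finally, since $k^2\equiv k\pmod2$, we have
$$
\beta(a,b)(x,x,u)\equiv x(a)u(b)-x(b)u(a)\pmod2.
$$
These two facts give $(iii)$. \qed

\section{Degeneration of an elliptic factor}

Let $A'$ be an abelian surface, let $N=H^1(A',\ZZ)$, and let
$\kappa\in\Lambda^2N_\CC$ be the class of a nonzero holomorphic $2$-form.
For $b\in[0,\infty)$ let $E_b=\CC/(\ZZ+\ZZ\tau_b)$, where $\tau_b$ is continuous
and $\Im\tau_b\to\infty$. Let $\rho:E_b\to\RR/\ZZ$ be given by
$\rho(\zeta)=\Im\zeta/\Im\tau_b$. Let $z_b$ be a fixed integer combination of
the images of finitely many continuous families of holomorphic maps
$C_{i,b}\to A'\times E_b$, where the $C_{i,b}$ are compact connected Riemann
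surfaces.

\begin{proposition}\label{cusp}
Assume that $w_{z_b}(-,-,\rho)$, restricted to $N\otimes N$, has a continuous
lift $\ell_b\in\Hom(\Lambda^2N,\RR)$, and that $\ell_b(\kappa)$ does not depend
on $b$. Then $\ell_b(\kappa)=n(\kappa)$ for some $n\in\Hom(\Lambda^2N,\ZZ)$.
\end{proposition}
\begin{proof}
Fix a flat K\"ahler metric on $A'$ and a norm on $\Hom(\Lambda^2N,\RR)$.
The genera of the $C_{i,b}$, their degrees over $E_b$, and the areas of their
maps to $A'$ are topological invariants, so they do not depend on $b$.
Neither do the constants implied below.

First we find a short slice. The number of critical values of the maps
$C_{i,b}\to E_b$, including the values of the constant maps, is bounded. So there
is an interval $I\subset(0,1)$, of length bounded from below, such that these
maps are unramified coverings over the annulus $\rho^{-1}(I)$. On its preimage
$\zeta$ is a local coordinate. If $h$ is the derivative with respect to $\zeta$
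of the map to $A'$, then the integral of $|h|^2$ over this preimage is bounded,
being part of the area. The annulus has height at least a constant times
$\Im\tau_b$. Hence for some $\vartheta\in I$ the integral of $|h|^2$ over the
circles $\{\rho=\vartheta\}$ is $O(1/\Im\tau_b)$.

These circles have bounded total length in the coordinate $\zeta$. By the
Cauchy--Schwarz inequality their images in $A'$ have total length
$O((\Im\tau_b)^{-1/2})$. Let $\gamma$ be the $1$-cycle on $A'$ formed by these
images with the coefficients of $z_b$. For large $b$ each loop lifts to
$\CC^2$ and bounds a cone there. So $\gamma=\partial D$, where $D$ has area
$O(1/\Im\tau_b)$.

Next we compute the harmonic volume. By proposition~\ref{vol}~$(i)$ we may
replace $z_b$ by its image in $A'\times\RR/\ZZ$. Cutting the curves along the
circles, we obtain a chain $z^\circ$ in $A'\times[\vartheta-1,\vartheta]$ with
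boundary $\gamma\times\{\vartheta\}-\gamma\times\{\vartheta-1\}$. The cycle
$$
z'=z^\circ-D\times\{\vartheta\}+D\times\{\vartheta-1\}
$$
maps to $z_b$ in $A'\times\RR/\ZZ$. Let $t$ be the coordinate on the interval.
Contracting the interval to $0$ we get $z'=z''+\partial\Psi$, where $z''$ lies in
$A'\times\{0\}$. For $x,y\in N$ we have $w_{z''}(x,y,\rho)=0$, because $\rho$
restricts to zero on this subtorus. So proposition~\ref{vol}~$(ii)$ and the
Stokes formula show that $w_{z_b}(x,y,\rho)$ has the lift
$$
\ell'_b(x\wedge y)=\int_{z'}t\,dx\wedge dy
=\int_{z^\circ}t\,dx\wedge dy-\int_Ddx\wedge dy.
$$
Since $|t|\le1$ and the areas are bounded, $\|\ell'_b\|\le c$ for a constant
$c$. A holomorphic $2$-form vanishes on a complex curve, so
$\ell'_b(\kappa)=-\int_D\kappa$ tends to $0$.

Finally, put $n_b=\ell_b-\ell'_b\in\Hom(\Lambda^2N,\ZZ)$. If $b'$ is close to
$b$, then
$$
\|n_b-n_{b'}\|\le2c+1,\qquad
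(n_b-n_{b'})(\kappa)=\ell'_{b'}(\kappa)-\ell'_b(\kappa).
$$
Only finitely many integral forms have norm at most $2c+1$, so their nonzero
values on $\kappa$ are bounded away from $0$. Therefore, for large $b$, the number
$n_b(\kappa)$ is locally constant in $b$, and hence constant. Its limit is the
constant $\ell_b(\kappa)$, so we can take $n=n_b$ with $b$ large.
\end{proof}

\end{document}
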